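\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\newcommand{\eps}{\varepsilon}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cK}{\mathcal K}
\newcommand{\bu}{\mathbf u}
\newcommand{\jb}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title[A sharp threshold for Prandtl layers with friction]{A sharp threshold for the uniform regularity\\ of Prandtl layers with Navier friction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study concave boundary layers of amplitude one for the plane Navier--Stokes equation, when the slip length is comparable with the thickness of the layer. We prove that the solution is bounded in a conormal Sobolev space, uniformly in the viscosity, if a scale invariant quantity computed at the wall is smaller than a universal constant defined by Airy functions. This constant is optimal: above it, Tollmien--Schlichting waves destroy the uniform bounds in a time which tends to zero. Below it, the Prandtl expansion follows by compactness.
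\end{abstract}
\maketitle

\section{Introduction}

We study the Navier--Stokes equation with viscosity $\eps^2$,
\begin{equation}\label{NS}
\partial_t\bu+\bu\cdot\nabla\bu+\nabla p=\eps^2\Delta\bu,\quad \nabla\cdot\bu=0,\quad (x,y)\in\T\times\R_+ ,
\end{equation}
where $\T=\R/2\pi\mathbb Z$, $\bu=(u_1,u_2)$ and the pressure is periodic. The fluid obeys the Navier friction law
\begin{equation}\label{N}
u_2=0,\quad \eps\,\partial_yu_1=\alpha u_1,\quad y=0 .
\end{equation}
The number $\alpha>0$ is fixed, so that the slip length $\eps/\alpha$ has the size of the boundary layer.

This regime lies between two well studied ones. When the slip length does not depend on $\eps$, the layer has amplitude $\eps$ \cite{IS} and the solution is uniformly bounded in conormal Sobolev spaces \cite{MR}. Under the no-slip condition, the layer has amplitude one, and Prandtl's expansion holds for analytic data \cite{SC} or when the initial vorticity vanishes near the wall \cite{Ma}. In Sobolev spaces there are two obstructions. The first is the inviscid instability of some profiles with an inflection point \cite{G1}. The second is the viscous instability of Tollmien and Schlichting \cite{GGN}, which also affects concave profiles. Because of it, the stability theory of concave layers \cite{GMM1,GMM2} is set in Gevrey classes.

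Wang, Wang and Xin \cite{WWX} observed that \eqref{N} is the scaling at which the layer becomes nonlinear. One expects
\begin{equation}\label{exp}
\bu=\bu^E(t,x,y)+\big(u^P(t,x,y/\eps)-U(t,x),\,0\big)+o(1),
\end{equation}
where $\bu^E$ solves the Euler equation, $U=u_1^E|_{y=0}$, and $u^P(t,x,z)$ solves the Prandtl equation with a Robin condition:
\begin{equation}\label{P}
u^P_t+u^Pu^P_x-u^P_z\int_0^zu^P_x-u^P_{zz}=U_t+UU_x,\quad (u^P_z-\alpha u^P)|_{z=0}=0,\quad u^P|_{z=\infty}=U.
\end{equation}
Tao, Wang and Zhang \cite{TWZ} justified \eqref{exp} for analytic data. Paddick \cite{Pa} raised the problem of understanding, through \eqref{N}, the transition from the stable Navier case to the unstable no-slip case. He proved the convergence to $\bu^E$ in $L^2$, and the instability in $L^\infty$ of the layers which are unstable for the Euler equation; other slip lengths are treated in \cite{QR1,QR2}. These instabilities are of the first kind. For the second kind, Bian and Grenier \cite{BG} indicate that the unstable modes persist when the slip length is a small multiple of $\eps^{5/4}$, the thickness of the viscous sublayer.

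These works leave open how much slip is needed to suppress the Tollmien--Schlichting waves of a concave layer. We shall show that the transition takes place within the scaling \eqref{N}, hence for slip lengths much larger than the sublayer, and we shall locate it exactly. It is governed by the \emph{wall number} of the initial velocity,
\begin{equation}\label{wall}
\frac{(\partial_yu_1)^2}{-u_1\,\Delta u_1}(0,x,0).
\end{equation}
To define its critical value, let $L_c=\partial_Y^2-i(Y-c)$ for $c\in\R$. This operator describes a wave of phase speed $c$ in the sublayer. Let $g$ and $\Theta$ be the bounded solutions on $\R_+$ of
$$L_cg=0,\quad g(0)=1,\qquad L_c\Theta=iY,\quad\Theta(0)=0,$$
and set
\begin{equation}\label{GD}
G(c)=\Im\int_0^\infty Yg\,dY,\qquad D(c)=\int_0^\infty|\Theta'|^2dY,\qquad \cW_*=\inf_{G(c)>0}\frac{D(c)}{G(c)} .
\end{equation}
We shall see that $0<\cW_*<\infty$. Heuristically, if $\cW$ is the wall number, friction feeds the wave at the rate $\cW G$ and viscosity damps it at the rate $D$.

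Let us describe the functional setting. We fix a smooth solution $\bu^E$ of the Euler equation on $[0,1]$, tangent to the wall, such that $\bu^E-(U_\infty,0)$ and its derivatives decay faster than any power of $y$, where $U_\infty$ is a constant. Its vorticity is $\omega^E=\partial_yu^E_1-\partial_xu^E_2$. In the variable $z=y/\eps$, we set $u=u_1$, $v=u_2/\eps$, $\omega=u_z-\eps^2v_x$, $\nabla_\eps=(\eps\partial_x,\partial_z)$ and $\Delta_\eps=\eps^2\partial_x^2+\partial_z^2$. Then \eqref{NS}, \eqref{N} become
\begin{equation}\label{vort}
\cT\omega:=(\partial_t+u\partial_x+v\partial_z-\Delta_\eps)\omega=0,\qquad v=0,\quad\omega=\alpha u\quad\text{for }z=0 .
\end{equation}
The vorticity of the layer is $w=\omega-\eps\,\omega^E(t,x,\eps z)$. We write $\jb z=1+|z|$, fix $\sigma\ge6$, and define
$$\rho_e=\eps^2\jb{\eps z}^{-4},\qquad \rho=\jb z^{-\sigma}+\rho_e,\qquad\varphi=\frac z{1+\eps z},\qquad Z=\varphi\,\partial_z,\qquad \cZ^\beta=\partial_t^{\beta_0}\partial_x^{\beta_1}Z^{\beta_2}.$$
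All our multi-indices satisfy $\beta_0\le1$. The conormal norms are
$$\|f\|^2=\int_{\T\times\R_+}\frac{f^2}\rho\,dx\,dz,\qquad\|f\|_j^2=\sum_{|\beta|\le j}\|\cZ^\beta f\|^2,$$
and $|f|_j$ is the same norm with $\beta_0=0$. At $t=0$, the time derivative is computed from the equation.

Let $m\ge8$ and $K\ge1$. Consider a smooth divergence free initial velocity which satisfies \eqref{N}, tends to $(U_\infty,0)$, and for which all the norms $\|w(0)\|_j$ are finite. We call it \emph{$K$-admissible} if
\begin{equation}\label{adm}
\|w(0)\|_m\le K,\qquad K^{-1}\rho\le H(0)\le2K\rho,\quad\text{where }H=K\rho_e-\omega_z .
\end{equation}
The second condition says that the layer is concave. Thanks to the term $K\rho_e$, it puts no sign condition on $\partial_y\omega^E$. We first state the uniform estimate.

\begin{theo}\label{th1}
Let $m\ge8$, $K\ge1$ and $0<\cW<\cW_*$. There exist $T,\eps_0,C>0$ with the following property. For $0<\eps\le\eps_0$ and for every $K$-admissible initial velocity whose wall number is everywhere at most $\cW$, the solution of \eqref{NS}, \eqref{N} satisfies $C^{-1}\rho\le H\le C\rho$ on $[0,T]$ and
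\begin{equation}\label{unif}
\sup_{[0,T]}\|w(t)\|_{m-1}^2+\int_0^T\|w(t)\|_m^2\,dt\le C .
\end{equation}
\end{theo}

The constant $\cW_*$ cannot be increased. Let $u^s(t,z)$ be a smooth solution, for small $t\geq0$, of $u^s_t=u^s_{zz}$ with $u^s_z=\alpha u^s$ for $z=0$, such that
\begin{equation}\label{shear}
|\partial_z^j(u^s-U_\infty)|\le C_j\jb z^{2-\sigma-j}\quad(j\ge0),\qquad -u^s_{zz}\ge C_0^{-1}\jb z^{-\sigma}.
\end{equation}
Then $(u^s(t,y/\eps),0)$ solves \eqref{NS}, \eqref{N}, and we take $\bu^E=(U_\infty,0)$.

\begin{theo}\label{th2}
Let $m\ge8$ and assume that the wall number $\cW$ of $u^s$ is larger than $\cW_*$. There exist $K$, $C$ and, for small $\eps$, $K$-admissible initial velocities whose wall numbers tend uniformly to $\cW$, such that, as $\eps\to0$,
$$\|(w^\eps-u^s_z)(0)\|_m\to0,\qquad\sup_{0\le t\le C\eps^{1/4}|\log\eps|}\|w^\eps(t)\|_{m-1}\to\infty .$$
\end{theo}

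Every value of the wall number occurs. Indeed, take a profile $u^s_0$ which satisfies \eqref{shear} and equals $\sin(az+b)$ near $0$, with $a>0$, $0<b<\pi/2$ and $a\cot b=\alpha$. It satisfies all the compatibility conditions for the heat equation, and its wall number is $\alpha^2/a^2$. It also provides admissible data for any Euler flow with $U(0,\cdot)>0$. One takes $w(0)=U(0,x)\partial_zu^s_0/u^s_0(\infty)$ and restores \eqref{N} by a corrector as in Section \ref{secth1}, which is $O(\sqrt\eps)$ by \eqref{hydro} below. The layer need not be small, since the wall number only depends on the profile at the wall. We do not decide the case $\cW=\cW_*$. Theorem \ref{th2} concerns uniform regularity, and does not claim a deviation of size one in $L^\infty$.

We now explain the proofs. The term $v\,\omega_z$ loses one tangential derivative. For inviscid concave flows this loss disappears when the enstrophy is weighted by $1/H$, as in \cite{G2,MW1}. With viscosity, the argument requires the vorticity to vanish at the wall, and we subtract a lifting of its boundary value, as is done in \cite{GMV,GMM2} for the no-slip condition. The lifting produces weighted enstrophy at a rate which is a quadratic form in the slip velocity, with symbol $\cW G$. Our main estimate shows that the equation forces the dissipation to be at least the quadratic form with symbol $D$. When $\cW<\cW_*$, no derivative is lost. We then close the nonlinear estimate by combining conormal energy estimates with pointwise bounds on the normal derivatives, following the scheme of \cite{MR}; the algebraic decay is propagated by the maximum principle as in \cite{MW2}. When $\cW>\cW_*$, the same estimate gives an upper bound for the growth rate. We construct an approximate wave in the triple deck scaling \cite{Sm} which attains this bound, so that it can be followed until it has grown by any power of $\eps^{-1}$.

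The bounds of Theorem \ref{th1} are strong enough to pass to the limit.

\begin{theo}\label{th3}
Consider a family of initial velocities as in Theorem \ref{th1}, such that $w^\eps(0)$ converges to $w_0$ in the sense of distributions. After reducing $T$, there is a solution $u^P$ of \eqref{P} on $[0,T]$ with $u^P_z(0)=w_0$ such that \eqref{exp} holds in $L^\infty([0,T]\times\T\times\R_+)$.
\end{theo}

Section \ref{secfirst} contains the estimates which do not use concavity. The linearized problem is studied with constant coefficients in Section \ref{secmodel} and with variable coefficients in Section \ref{seclin}. The three theorems are proved in Sections \ref{secth1}, \ref{secth2} and \ref{secth3}. The constants implicit in $\lesssim$ and $\simeq$ never depend on $\eps$.

\section{A first energy estimate}\label{secfirst}

We allow $\eps\in[0,1]$. Let $\Phi=\Phi[f]$ solve $\Delta_\eps\Phi=f$, with $\Phi=0$ for $z=0$ and $\Phi_z\to0$ at infinity. Thus $\bu-\bu^E=(\Phi[w]_z,-\eps\Phi[w]_x)$. For the Fourier mode $k$, with $\kappa=\eps|k|$, we have
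\begin{equation}\label{BS}
\partial_z\hat\Phi(z)=\frac12\int_0^\infty\big(\operatorname{sgn}(z-z')e^{-\kappa|z-z'|}-e^{-\kappa(z+z')}\big)\hat f(z')\,dz' .
\end{equation}
In particular the slip velocity $b=\Phi_z|_{z=0}$ is given by $\hat b=-\int_0^\infty e^{-\kappa z}\hat f\,dz$, and
\begin{equation}\label{BS2}
\Big|\partial_z\hat\Phi+\int_z^\infty\hat f\Big|+|\kappa\hat\Phi|\lesssim\int_0^\infty\min(1,\kappa z')|\hat f(z')|\,dz' .
\end{equation}
Since $\int\min(1,\eps z)^2\rho\,dz\lesssim\eps$, summation over $k$ gives
\begin{equation}\label{hydro}
\Big\|\Phi_z+\int_z^\infty f\Big\|_{L^\infty}+\|\eps\Phi_x\|_{L^\infty}\lesssim\sqrt\eps\,|f|_2 .
\end{equation}
An integration by parts gives the cancellation
\begin{equation}\label{cancel}
\int\Phi_x\,f\,dx\,dz=0 .
\end{equation}
We write $[a]=\|a\|_{L^2}+\|a\|_{L^\infty_zL^2_x}$.

\begin{lem}\label{lemBS}
We have
\begin{gather}
\|\nabla_\eps^2\Phi\|_{L^2}+\|\jb{\eps z}^2\eps\Phi_x\|_{L^\infty_zL^2_x}\lesssim\|f\|,\label{e1}\\
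[\cZ^\beta\nabla_\eps\Phi]\lesssim\|f\|_{|\beta|},\qquad[\cZ^\beta(\Phi_x/\varphi)]\lesssim\|f\|_{|\beta|+1}.\label{e2}
\end{gather}
In the last estimate, $|\beta|+1$ can be replaced by $|\beta|$ if $\beta_2\ge1$.
\end{lem}

\begin{proof}
The first term in \eqref{e1} equals $\|f\|_{L^2}$. For the second one, we use $|\kappa\hat\Phi|\le\int e^{-\eps|z-z'|}|\hat f|\,dz'$ and $\int e^{-2\eps|z-z'|}\rho(z')\,dz'\lesssim\jb{\eps z}^{-4}$.

Let $\beta=0$ in \eqref{e2}. The $L^\infty_zL^2_x$ bound for $\nabla_\eps\Phi$ follows from \eqref{BS2} and $\int\rho\lesssim1$. Hardy's inequality gives $\|\nabla_\eps\Phi\|_{L^2}\lesssim\|zf\|_{L^2}\lesssim\|f\|$, since $z^2\rho\lesssim1$. Next, $\Phi_x/\varphi=z^{-1}\int_0^z\Phi_{xz}+\eps\Phi_x$, and Hardy's inequality applies again. The derivatives $\partial_t$, $\partial_x$ commute with $\Phi[\cdot]$. For $Z$, we argue by induction with the identities
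$$Z\Phi_z=\varphi f-\eps\varphi\,\partial_x(\eps\Phi_x),\qquad Z(\eps\Phi_x)=\eps\varphi\,\partial_x\Phi_z,\qquad Z(\Phi_x/\varphi)=\partial_x\Phi_z-\varphi'\Phi_x/\varphi .$$
The functions $\eps\varphi$, $\varphi'$ and their $Z$ derivatives are bounded. Moreover $[\varphi f]\lesssim|f|_1$, because $\varphi\rho+\varphi^2\rho\lesssim1$ and $|\partial_z(\varphi f^2/\rho)|\lesssim(f^2+|Zf|^2)/\rho$. The third identity gives the last assertion.
\end{proof}

The nonlinearity is $Q(f,f')=\Phi[f]_z\,\partial_xf'-(\Phi[f]_x/\varphi)\,Zf'$. Let $a$ be one of the functions in \eqref{e2}, estimated there by $\|f\|_p$, and let $q=|\beta'|$. The Sobolev embedding in $x$, applied to either factor, gives
\begin{equation}\label{prod}
\|a\,\cZ^{\beta'}f'\|\lesssim\min\big(\|f\|_{p+1}\|f'\|_q,\ \|f\|_p\|f'\|_{q+1}\big).
\end{equation}
These estimates also hold without time derivatives. In particular,
\begin{equation}\label{Q}
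\|Q(f,f)\|\lesssim|f|_1|f|_2,\qquad\|Q(f,f)\|_j\lesssim\|f\|_{j+2}^2 .
\end{equation}

\begin{prop}\label{stokes}
Let $\partial_tf-\Delta_\eps f=S$, with $f=\alpha\Phi[f]_z$ for $z=0$. For $j\geq0$ and $t\le1$,
$$\|f(t)\|_j^2+\sum_{|\beta|\le j}\int_0^t\|\nabla_\eps\cZ^\beta f\|^2\lesssim\|f(0)\|_j^2+\int_0^t\|S\|_j\|f\|_j .$$
\end{prop}

\begin{proof}
The formula for $\hat b$ and the equation give $\partial_z\hat f|_{z=0}=\partial_t\hat b-\alpha\kappa\hat b+\int e^{-\kappa z}\hat S\,dz$. Moreover $\sum_k(1+\kappa)|\hat b|^2\lesssim\|f\|^2$. We multiply the equation by $f/\rho$ and use this expression in the boundary term. Since $|\rho'|\lesssim\rho$, we find
$$\frac d{dt}\Big(\|f\|^2+\frac\alpha{\rho(0)}\|b\|_{L^2(\T)}^2\Big)+\|\nabla_\eps f\|^2\lesssim\|f\|^2+\|S\|\|f\| .$$
The same holds for $\cZ^\beta f$ if $\beta_2=0$. If $\beta_2\ge1$, then $\cZ^\beta f$ vanishes at the wall. Since $[Z,\partial_z^2]=-2\varphi'\partial_z^2-\varphi''\partial_z$, the commutator $[\cZ^\beta,\partial_z^2]$ is a combination of $\partial_z^2\cZ^{\beta'}$ and $\partial_z\cZ^{\beta'}$, $|\beta'|<|\beta|$, with coefficients bounded in $W^{1,\infty}$. One integration by parts yields
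\begin{equation}\label{Zest}
\frac d{dt}\|\cZ^\beta f\|^2+\|\nabla_\eps\cZ^\beta f\|^2\le C\|\cZ^\beta f\|^2+C\sum_{|\beta'|<|\beta|}\|\partial_z\cZ^{\beta'}f\|^2+2\int\frac{\cZ^\beta S\,\cZ^\beta f}\rho .
\end{equation}
We conclude by induction on $|\beta|$ and Gronwall's lemma.
\end{proof}

\section{The case of constant coefficients}\label{secmodel}

For $\Re\lambda\ge0$, the bounded solution of $g''=(\lambda+iY)g$, $g(0)=1$, is
$$g_\lambda(Y)=\operatorname{Ai}\big(e^{i\pi/6}Y+e^{-i\pi/3}\lambda\big)/\operatorname{Ai}\big(e^{-i\pi/3}\lambda\big).$$
The denominator does not vanish, since the zeros of $\operatorname{Ai}$ are negative. The solutions which are not multiples of $g_\lambda$ grow faster than any power of $Y$. The functions in \eqref{GD} are $g=g_{-ic}$ and
$$\Theta(Y)=-1-ic\,\Sigma(Y-c)+\big(1+ic\,\Sigma(-c)\big)g(Y),\qquad\Sigma(Y)=\int_0^\infty e^{-iYr-r^3/3}\,dr .$$
Indeed $\Sigma''-iY\Sigma=-1$. Integration by parts in $r$ shows that, locally uniformly in $c$,
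\begin{equation}\label{Thinf}
\partial_Y^j\Big(\Theta+\frac Y{Y-c}\Big)=O(Y^{-4-j}),\quad Y\to\infty .
\end{equation}
Thus $D$ is continuous and positive. Multiplying $L_c\Theta=iY$ by $\overline\Theta$, we get
\begin{equation}\label{Did}
D(c)=-\int_0^\infty Y\Im\Theta\,dY .
\end{equation}

\begin{lem}\label{airy}
For $\Re\lambda\ge0$ we have $|g_\lambda|+\jb\lambda^{-1/2}|g_\lambda'|\le Ce^{-\jb\lambda^{1/2}Y/C}$. The function $\Pi(\lambda)=\int_0^\infty Yg_\lambda$ is continuous, and $\lambda\Pi(\lambda)\to1$ as $|\lambda|\to\infty$. Moreover $G(c)<0$ for $c\le0$.
\end{lem}

\begin{proof}
Let $p(\lambda)=-g_\lambda'(0)$. Then $\Re p=\int|g_\lambda'|^2+\Re\lambda\,|g_\lambda|^2>0$, and $p(\lambda)\sim\sqrt\lambda$ at infinity by the asymptotics of $\operatorname{Ai}$. Hence $\Re p\simeq|p|\simeq\jb\lambda^{1/2}$. We have
$$g_\lambda(Y)=\exp\Big(-\int_0^Yp(\lambda+iY')\,dY'\Big),$$
and $|\lambda+iY'|\ge|\lambda|/4$ on at least half of $[0,Y]$. This gives the bounds. The properties of $\Pi$ follow by dominated convergence.

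Let $P$ be the decaying function with $P''=g$. Then $P(0)=\Pi(-ic)$ and $P'''=i((Y-c)P'-P)$. We multiply by $Y\overline P'-\overline P$, integrate, and take the imaginary part:
$$-G(c)=\int_0^\infty\big(Y(Y-c)|P'|^2+2|P|^2\big)\,dY-\frac c2|P(0)|^2 .$$
The right-hand side is positive for $c\le0$.
\end{proof}

We shall bound the dissipation from below by duality. Call \emph{test function} a function $\zeta\in C_c^\infty((0,\infty);\mathbb C)$ with $\int Y\zeta=1$. We set
$$\zeta^c(Y)=\jb c^{-2}\zeta(Y/\jb c),\qquad N_\zeta(c)=\Big\|\int_Y^\infty L_c\zeta^c\Big\|^2_{L^2(\R_+)} .$$
By scaling, $N_\zeta(c)/\jb c$ extends to a positive continuous function on $[-\infty,+\infty]$, whose value at $+\infty$ is $\|\int_Y^\infty(Y'-1)\zeta\,dY'\|^2_{L^2}$. Since $\int\Theta L_c\zeta^c=i$, we have $DN_\zeta\ge1$, and so $D\gtrsim\jb c^{-1}$. By Lemma \ref{airy}, $|G|\lesssim\jb c^{-1}$ and $cG(c)\to1$. It follows that $0<\cW_*<\infty$. If $\cW>\cW_*$, then
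$$\gamma_*=\max_{c\in\R}\big(\cW G(c)-D(c)\big)$$
is positive and is attained at some $c_*>0$.

\begin{lem}\label{dual}
Let $\cW>0$ and $\gamma\ge0$ satisfy $\cW G-D<\gamma$ on $\R$. There exist $\vartheta\in(0,1)$ and a piecewise constant choice $c\mapsto\zeta$ among finitely many test functions such that $N(c)=N_\zeta(c)$ satisfies
$$N(c)\simeq\jb c,\qquad\cW\max(G(c),0)\le\gamma+\frac\vartheta{N(c)} .$$
\end{lem}

\begin{proof}
Fix $c\in\R$. The functions $\int_Y^\infty L_c\psi$, $\psi\in C_c^\infty(0,\infty)$, are dense in $L^2$. Indeed, if $\theta'\in L^2$ annihilates them and $\theta(0)=0$, then $L_c\theta=0$, so that $\theta$ is a multiple of $g$ and must vanish. Approximating $\overline\Theta'$ by such functions, we get $\inf_\zeta N_\zeta(c)=1/D(c)$.

For each $\zeta$, the function $\max(\cW G-\gamma,0)N_\zeta$ is continuous on $[-\infty,+\infty]$. At any given point, a suitable $\zeta$ makes it smaller than one. For finite $c$ this was just shown. At $-\infty$ the function vanishes, and at $+\infty$ we take $\zeta\geq0$ concentrated near $Y=1$. The lemma follows by compactness.
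\end{proof}

\section{The case of variable coefficients}\label{seclin}

Let $\eps\in[0,1]$, let $u$ and $\omega$ be given on $[0,T]$, and set $v=-\int_0^zu_x$ and $H=K\rho_e-\omega_z$. We consider
\begin{equation}\label{lin}
\cT f-\omega_z\,\Phi[f]_x=F,\qquad f=\alpha\Phi[f]_z\quad\text{for }z=0 .
\end{equation}
Solutions are continuous in time for the norm $\|\cdot\|$, with $\|f_x\|+\|f_z\|\in L^2(0,T)$. The source is measured by $\|F\|_*=\|\min(z,1)F\|$. Let $s(x)=u_z(0,x,0)$ and $h(x)=H(0,x,0)$. We assume that, for some $M\geq K$,
\begin{equation}\label{coef}
\begin{gathered}
\sum_{i\le3}|\partial_x^iu|+|u_z|+|u_{xz}|+|u_{zz}|+|H_x|+\int_0^1H_z^2\,dz\le M,\\
M^{-1}\rho\le H\le M\rho,\qquad|\cT H|\le M\rho,\\
s\ge M^{-1},\qquad|u_z(t,x,0)-s(x)|+|H(t,x,0)-h(x)|\le Mt^{1/4}.
\end{gathered}
\end{equation}

\begin{prop}\label{main}
Assume \eqref{coef} and $\alpha s/h\le\cW$. Consider one of the following cases.
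\begin{itemize}
\item[(i)] $\cW<\cW_*$. We set $\mu=0$.
\item[(ii)] $\cW>\cW_*$, $u=u(t,z)$, $\omega=u_z$, and $f$ only contains the Fourier modes $\pm k$. We fix $\gamma'>\gamma_*$ and set $\mu=\gamma'hs^{-1}(sk)^{1/3}$.
\end{itemize}
There exist $T_0,\eps_0,k_0,C$, depending only on $M,\cW,\alpha,\sigma$ and, in case {\rm(ii)}, $\gamma'$, such that for $T\le T_0$, $\eps\le\eps_0$ and, in case {\rm(ii)}, $k\ge k_0$,
\begin{equation}\label{mainest}
\int_0^T\|f\|^2dt\le CTe^{2\mu T}\Big(\|f(0)\|^2+\int_0^Te^{-2\mu t}\|F\|_*^2\,dt\Big).
\end{equation}
\end{prop}

\subsection{Notations}
We apply Lemma \ref{dual} with $\gamma=0$ in case (i) and with some $\gamma\in(\gamma_*,\gamma')$ in case (ii). The proof uses a small parameter $\eta$. Only the constants written $C_\eta$ depend on it, and $o(1)$ tends to zero with $\eta$. We take $z_0=\eta^2$, $T_0=\eta^4$, and $\eps_0$ small in terms of $\eta$. The lower order terms will be bounded by
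$$\cR^2=\|f(0)\|^2+\int_0^T\big(\|f\|^2+\|F\|_*^2\big)dt .$$
Since $\|\rho_e\Phi_x\|\le\|\eps\Phi_x\|_{L^2}\lesssim\|f\|$, we may modify $F$ and write \eqref{lin} as $\cT f+H\Phi_x=F$.

We follow the flow along the wall. Let $x=X(t,\xi)$, where $\partial_tX=u(t,X,0)$ and $X(0,\xi)=\xi$. With $J=\partial_\xi X$ and $\tilde u=u-u|_{z=0}$, we have in the variables $(t,\xi,z)$
$$\cT=\partial_t+J^{-1}\tilde u\,\partial_\xi+v\partial_z-\partial_z^2-\eps^2(J^{-1}\partial_\xi)^2 .$$
Choose smooth functions $\chi_j(\xi)\geq0$ with $\sum\chi_j^2=1$, whose supports have length at most $\eta$ and bounded overlap. In case (ii) we use the single function $\chi_1=1$. Let $s_j$, $h_j$ be the values of $s$, $h$ at a point of the support of $\chi_j$. On this support, \eqref{coef} gives
\begin{equation}\label{freeze}
|J-1|\lesssim\eta,\qquad|J^{-1}\tilde u-s_jz|\lesssim\eta z+z^2,\qquad|H-h_j|\lesssim\eta\quad\text{for }z\le z_0 .
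\end{equation}
We extend $\Phi=\Phi[f]$ and $b=\Phi_z|_{z=0}$ by zero for $t\notin[0,T]$, and set $b_j=\chi_jb$. In this section a hat is the unitary Fourier transform in $(t,\xi)$. The dual variables are $(\tau,k)$, and integrals over frequencies include the sum over $k$. We define
$$\Lambda=|\tau|+\Gamma+\eps^2k^2+|k|^{2/3},\qquad\cB^2=\sum_j\int\frac{|k|}\Lambda|\hat b_j|^2,$$
where $\Gamma\ge1$ will be fixed independently of $\eta$. For $k\neq0$, let
$$c=-\operatorname{sgn}(k)\,\tau|s_jk|^{-2/3},\qquad\ell=\jb c\,|s_jk|^{-1/3}.$$
The test functions of Lemma \ref{dual} are supported in some interval $(0,C_1)$. Let $\mathcal A_j$ be the set of frequencies where $\Gamma+\eps^2k^2\le\eta|k|^{2/3}$ and $C_1\ell\le z_0$. Under the first condition, $|k|/\Lambda\simeq1/\ell$. When it fails, $|k|/\Lambda\le|k|^{1/3}\le C_\eta(1+\eps|k|)$. The trace inequality for $\chi_j\Phi_z$ and Lemma \ref{lemBS} therefore give
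\begin{equation}\label{low}
\sum_j\int_{\mathcal A_j^c}\frac{|k|}\Lambda|\hat b_j|^2\le C_\eta\sum_j\int(1+\eps|k|)|\hat b_j|^2\le C_\eta\cR^2 .
\end{equation}

\subsection{Lifting of the boundary value}
We set $f^b=\alpha\sum_j\chi_jB_j$, where $B_j$ vanishes for $t<0$ and solves
$$(\partial_t+\Gamma+s_jz\partial_\xi-\partial_z^2-\eps^2\partial_\xi^2)B_j=0,\qquad B_j|_{z=0}=b_j .$$
The values of $f^b$ up to a time $t\le T$ do not depend on $T$. Near the wall, $f\in L^2_tH^1\cap H^1_tH^{-1}$, so that $b_j\in H^{1/4}_tL^2_\xi\cap L^2_tH^1_\xi$ by the parabolic trace theorem \cite{LM} and Lemma \ref{lemBS}. Hence $f^b$ has the same regularity as $f$, and $f^b(0)=0$. For $k>0$,
$$\hat B_j=\hat b_j\,g_\lambda\big((s_jk)^{1/3}z\big),\qquad\lambda=(i\tau+\Gamma+\eps^2k^2)(s_jk)^{-2/3}.$$
Negative $k$ are obtained by conjugation, and $\hat B_j=\hat b_je^{-z\sqrt{i\tau+\Gamma}}$ for $k=0$. By Lemma \ref{airy}, for each $n\ge0$,
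\begin{equation}\label{Bj}
\int_0^\infty z^{2n}\big(|\hat B_j|^2+\Lambda^{-1}|\partial_z\hat B_j|^2\big)\frac{dz}\rho\lesssim\Lambda^{-n-1/2}|\hat b_j|^2 .
\end{equation}
Since $\|b\|_{L^2(\T)}\lesssim\|f\|$, we can fix $\Gamma$ so that
\begin{equation}\label{half}
\int_0^T\|f^b\|^2\le\frac14\int_0^T\|f\|^2 .
\end{equation}
We claim that $R=\cT f^b$ satisfies
\begin{equation}\label{Rest}
\Big(\int_0^T\|R\|_*^2\Big)^{1/2}\le C\eta\cB+C_\eta\cR .
\end{equation}
Indeed, by \eqref{freeze}, $|R|$ is bounded by the sum over $j$ of
$$C\eta z|\partial_\xi B_j|+C_\eta\big(z^2|\partial_\xi B_j|+z|\partial_zB_j|+\jb z|B_j|+\eps^2|\partial_\xi B_j|+\eps^2|\partial_\xi^2B_j|\big).$$
We multiply by $z$ and use \eqref{Bj}. The first term gives $C\eta\cB$, since $k^2\Lambda^{-5/2}\le|k|/\Lambda$. The others are controlled by \eqref{low}, since $k^2\Lambda^{-7/2}\le1$ and $\eps^4k^4\Lambda^{-3/2}\le\eps|k|$.

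\subsection{Weighted energy estimate}
The functions $\tilde f=f-f^b$ and $\theta=\tilde f/H$ vanish at the wall, and
$$\cT(H\theta^2)=2\theta\,\cT\tilde f-\theta^2\cT H-2H|\nabla_\eps\theta|^2,\qquad\cT\tilde f=F-R-H\Phi_x .$$
We integrate in $(t,x,z)$, first with a cut-off for large $z$. By \eqref{cancel}, $-\int\Phi_x\tilde f=\int\Phi_xf^b$. Let
$$\cY^2=\int_0^T\!\!\int H|\nabla_\eps\theta|^2+\frac12\int_{z<z_0}H\theta^2(T),\qquad I=\int_0^T\!\!\int\Phi_xf^b .$$
We estimate $\int\theta(F-R)$ by Hardy's inequality and \eqref{Rest}, and obtain
\begin{equation}\label{energy}
\frac12\int_{z>z_0}H\theta^2(T)+\cY^2\le I+C\eta(\cY^2+\cB^2)+C_\eta\cR^2 .
\end{equation}

Let us compute $I$. We have $\Phi_x\,dx=\partial_\xi\Phi\,d\xi$ and $\chi_j\Phi=zb_j+A_0$, where
\begin{equation}\label{A0}
|\hat A_0(z)|\le z^{3/2}\|\partial_z^2\hat A_0\|_{L^2(0,z)},\qquad\partial_z^2A_0=\chi_j\Phi_{zz}.
\end{equation}
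By \eqref{Bj}, \eqref{e1} and $|k|\Lambda^{-5/4}\le(|k|/\Lambda)^{1/2}$, the terms $\partial_\xi A_0\,B_j$ contribute at most $C\cB\cR$. The terms $\chi_j'\Phi B_j$ contribute at most $C_\eta\cR^2$. By Plancherel's identity, $\alpha\int z\,\partial_\xi b_j\,B_j$ is the quadratic form in $\hat b_j$ whose symbol is, for $k>0$,
$$\alpha s_j^{-1}(s_jk)^{1/3}\Im\Pi(\lambda)=O(k/\Lambda).$$
On $\mathcal A_j$ we have $\lambda=-ic+O(\eta)$, and Lemma \ref{airy} gives $\Im\Pi(\lambda)=G(c)+o(1)\jb c^{-1}$. Since $\alpha/s_j\le\cW h_j/s_j^2$, Lemma \ref{dual} and \eqref{low} yield
\begin{equation}\label{Iest}
I\le\vartheta\cB_1^2+\gamma\sum_j\frac{h_j}{s_j^2}\int|s_jk|^{1/3}|\hat b_j|^2+o(1)\cB^2+C_\eta\cR^2,\qquad\cB_1^2=\sum_j\frac{h_j}{s_j^2}\int_{\mathcal A_j}\frac{|s_jk|^{1/3}}{N(c)}|\hat b_j|^2 .
\end{equation}
The main point is that $\cY$ controls $\cB_1$ with constant almost one.

\begin{lem}\label{trace}
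We have $\cB_1\le(1+C\eta)\cY+C\eta\cB+C_\eta\cR$.
\end{lem}

We admit this lemma for the moment and finish the proof of Proposition \ref{main}. Since $N\simeq\jb c$, \eqref{low} gives $\cB\le C\cB_1+C_\eta\cR$. For small $\eta$, we deduce that $\cB\le C\cY+C_\eta\cR$. Let
$$\mathcal E(t)=\int_{z>z_0}H\theta^2+\frac{1-\vartheta}2\int_{z<z_0}H\theta^2\simeq\|\tilde f(t)\|^2 .$$
For $\eta$ small enough, \eqref{energy}, \eqref{Iest} and Lemma \ref{trace} give
\begin{equation}\label{final}
\mathcal E(T)\le2\gamma\sum_j\frac{h_j}{s_j^2}\int|s_jk|^{1/3}|\hat b_j|^2+C_\eta\cR^2 .
\end{equation}
By \eqref{half}, $\int_0^T\|f\|^2\lesssim\int_0^T\mathcal E$. In case (i) the first term in \eqref{final} is absent.

In case (ii), we have $b=-\int e^{-\kappa z}(\tilde f+f^b)\,dz$. By Lemma \ref{airy}, the contribution of $f^b$ has $L^2$ norm at most $Ck^{-1/3}\|b\|_{L^2}$. Moreover $\int_0^\infty H\,dz=u_z(t,0)+O(\eps)\le s+C\eta$ and $\int_0^{z_0}H\,dz\lesssim\eta^2$. The Cauchy--Schwarz inequality gives
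$$\|b\|^2_{L^2((0,T)\times\T)}\le(1+Ck^{-1/3})(s+C\eta)\int_0^T\mathcal E .$$
Recall that $\gamma<\gamma'$. We fix $\eta$ small, and then $k_0$ large. In both cases we arrive at
$$\mathcal E(T)\le(2\mu+C)\int_0^T\mathcal E+C\Big(\|f(0)\|^2+\int_0^T\|F\|_*^2\Big).$$
This also holds with $T$ replaced by any smaller time, for the same function $\mathcal E$. Gronwall's lemma bounds $\mathcal E$, and \eqref{mainest} follows by integration in time.

\subsection{Proof of Lemma \ref{trace}}
Let $\theta_j=J\chi_j\theta$ for $0<t<T$ and $z<z_0$. We multiply the equation for $\tilde f=H\theta$ by $J\chi_j/H$ and find
\begin{equation}\label{local}
(\partial_t+s_jz\partial_\xi-\partial_z^2)\theta_j+z\,\partial_\xi b_j=\partial_\xi(A_1-A_0)+\eps^2\partial_\xi^2A_2+\partial_zA_3+A_4 ,
\end{equation}
where $A_0$ is as above and
\begin{gather*}
A_1=(s_jz-J^{-1}\tilde u)\theta_j,\qquad A_2=J^{-2}\theta_j,\qquad A_3=2\int_0^z\frac{H_z}H\,\partial_z\theta_j,\\
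|A_4|\le C\chi_j(|F|+|R|)+Cz|\partial_z\theta_j|+C_\eta\big(|\theta|+|\Phi|+\eps^2|\theta_x|\big).
\end{gather*}
Let $\mathbf A_j=(\partial_z^2A_0,\ A_1/z^2,\ \eta A_2/z,\ A_3,\ zA_4)$. We use \eqref{freeze} and Hardy's inequality for $A_1$ and $A_2$, the bound $|A_3|\lesssim\|\partial_z\theta_j\|_{L^2(0,z_0)}$ for $A_3$, and \eqref{Rest} for $A_4$. Since $z_0=\eta^2$ and $\eps\le\eps_0$, we get
\begin{equation}\label{Aest}
\Big(\sum_j\|\mathbf A_j\|^2_{L^2((0,T)\times\T\times(0,z_0))}\Big)^{1/2}\le C\eta(\cY+\cB)+C_\eta\cR .
\end{equation}

We now extend \eqref{local} to all times. The $A_i$ are extended by zero, and so is $\theta_j$ for $t<0$. For $t>T$, we let $\theta_j$ solve $(\partial_t+s_jz\partial_\xi-\partial_z^2)\theta_j=0$ in $z>0$, with the Dirichlet condition and the initial value $\theta_j(T)\mathbf 1_{z<z_0}$. The total dissipation of this solution is at most $\frac12\|\theta_j(T)\|^2_{L^2(z<z_0)}$. This explains the last term in the definition of $\cY$, and \eqref{freeze} gives
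\begin{equation}\label{diss}
\sum_jh_j\|\partial_z\theta_j\|^2_{L^2(\R\times\T\times(0,z_0))}\le(1+C\eta)\cY^2 .
\end{equation}
Equation \eqref{local} then holds for $t\in\R$ and $z<z_0$, with the additional source $\delta_{t=0}\,\theta_j(0)$.

Fix $(\tau,k)\in\mathcal A_j$, say with $k>0$, and let $\zeta$ be the test function attached to $c$. We integrate the Fourier transform of \eqref{local} against $\psi(z)=\ell^{-2}\zeta(z/\ell)$. This function is supported in $(0,z_0)$, where $z\simeq\ell$, and $\int z\psi=1$. Thus $z\partial_\xi b_j$ gives $ik\hat b_j$. The change of variable $Y=(s_jk)^{1/3}z$ and the definition of $N$ give
$$\Big|\int\hat\theta_j\,(i\tau+is_jkz-\partial_z^2)\psi\,dz\Big|\le(s_jk)^{5/6}N(c)^{1/2}\|\partial_z\hat\theta_j\|_{L^2(0,z_0)} .$$
We divide by $(s_jk)^{5/6}N^{1/2}\simeq k\ell^{1/2}$. By \eqref{A0} and the Cauchy--Schwarz inequality, the terms containing $A_0,\dots,A_4$ are then bounded by constants times the $L^2(0,z_0)$ norms of
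$$\partial_z^2\hat A_0,\qquad\frac{\hat A_1}{z^2},\qquad\frac{\eps^2k^2}{k\ell}\,\frac{\hat A_2}z,\qquad\frac{\hat A_3}{k\ell^3},\qquad\frac{z\hat A_4}{k\ell^3}.$$
On $\mathcal A_j$ we have $k\ell^3\gtrsim1$ and $\eps^2k^2\lesssim\eta k\ell$. Hence, with norms in $L^2(0,z_0)$,
$$\frac{(s_jk)^{1/6}}{s_jN(c)^{1/2}}|\hat b_j|\le\|\partial_z\hat\theta_j\|_{L^2}+C\|\hat{\mathbf A}_j\|_{L^2}+\frac C{k\ell^2}\|\theta_{j,k}(0)\|_{L^2},$$
where $\theta_{j,k}(0)$ is the $k$-th Fourier coefficient of $\theta_j(0)$. We have $\int(k\ell^2)^{-2}d\tau\lesssim\int\jb c^{-4}dc$. It remains to multiply by $h_j^{1/2}$, take the $L^2$ norm in $(j,\tau,k)$, and use \eqref{Aest} and \eqref{diss}. Lemma \ref{trace} and Proposition \ref{main} are proved.

\section{Proof of Theorem \ref{th1}}\label{secth1}

We first make the boundary condition homogeneous. Let $\chi$ be smooth, compactly supported and equal to $z^2/2$ near $0$. We set
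\begin{gather*}
\psi^c=(\alpha U-\eps\omega^E|_{y=0})\chi(z),\qquad\omega^e=\eps\omega^E+\Delta_\eps\psi^c,\\
u^e=u_1^E+\psi^c_z,\qquad v^e=\eps^{-1}u_2^E-\psi^c_x,
\end{gather*}
where the Euler flow is evaluated at $y=\eps z$. In this section $w$ stands for $\omega-\omega^e$, which changes its norms by bounded amounts. We have $u=u^e+\Phi[w]_z$, $v=v^e-\Phi[w]_x$ and
\begin{equation}\label{weq}
\begin{gathered}
\partial_tw-\Delta_\eps w=S:=S^e-Q(w,w)-Q(w,\omega^e)-u^ew_x-(v^e/\varphi)Zw,\\
w=\alpha\Phi[w]_z\quad\text{for }z=0 .
\end{gathered}
\end{equation}
The source $S^e$ is the sum of $\eps^3\Delta\omega^E$ and of uniformly smooth terms supported where $\chi$ is, so that $\|S^e\|_m\lesssim1$. The conormal derivatives of $u^e$ and $v^e/\varphi$ are bounded, and those of $\omega^e$ are $O(\sqrt\rho)$.

The term $S$ costs one derivative $\partial_x$ or $Z$, which is bounded by $\eps^{-1}\nabla_\eps$. For fixed $\eps>0$, Proposition \ref{stokes}, \eqref{prod} and the usual fixed point argument thus give a unique solution for which all the norms $\|w\|_j$ are finite and continuous. It persists as long as $\|w\|_{m-1}$ is bounded. It therefore suffices to prove a priori estimates. We assume that
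\begin{equation}\label{boot}
\|w(t)\|_{m-1}\le M_0\quad\text{on }[0,T],
\end{equation}
and we allow the constants, and the smallness of $T$ and $\eps$, to depend on $M_0$. By \eqref{e2} and \eqref{prod}, where the extra derivative is put on the factor of lower order,
\begin{equation}\label{Sest}
\|S\|_{m-2}\lesssim1,\qquad\|S\|_{m-1}\lesssim1+\|w\|_m .
\end{equation}

\subsection{$L^\infty$ estimates}
\begin{prop}\label{Linf}
For small $T$ and $\eps$, the bounds \eqref{coef} hold with $M$ independent of $\eps$.
\end{prop}

\begin{proof}
The equation and \eqref{Sest} give $\|\partial_x^iw_{zz}\|\lesssim1$ for $i\le2$. By the Sobolev embedding on unit intervals in $z$,
\begin{equation}\label{point}
|\omega|+|\omega_x|+|\omega_z|+|\omega_{xz}|\lesssim\sqrt\rho,\qquad\int_0^1\omega_{zz}^2\,dz\lesssim1 .
\end{equation}
Locally in $z$, $w$ is Lipschitz in time with values in $H^1_xL^2_z$, and bounded in $H^1_xH^2_z$. By interpolation, $\omega$ and $\omega_z$ are locally uniformly $C^{1/4}$ in time. Next,
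$$u_z=\omega+\eps^2v_x,\qquad u_{zz}=\omega_z-\eps^2u_{xx}.$$
Lemma \ref{lemBS} thus gives the bounds on $u$ in \eqref{coef}, together with $|u_z|\lesssim\sqrt\rho$ and $|v|\lesssim\varphi$. At the wall $u_z=\omega$, and $s=\int_0^\infty(H(0)-K\rho_e)\,dz$ is bounded below for small $\eps$.

It remains to estimate $H$. Differentiating \eqref{vort} in $z$ and using $|\cT\rho|+|\cT\rho_e|\lesssim\rho$, we find
$$\cT H-u_xH=u_z\omega_x-Ku_x\rho_e+K\cT\rho_e=O(\rho).$$
For $C$ large and $T$ small, $((2K)^{-1}-Ct)\rho$ is a subsolution of this equation and $(3K+Ct)\rho$ is a supersolution. They enclose $H$ at $t=0$ by \eqref{adm}, and at $z=0$ by the H\"older continuity in time. Since $H$ is bounded, the maximum principle gives $(4K)^{-1}\rho\le H\le4K\rho$. The bound on $\cT H$ follows.
\end{proof}

\subsection{Conormal energy estimates}
Proposition \ref{stokes} and \eqref{Sest} give
\begin{equation}\label{lowest}
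\sup_{[0,T]}\|w\|_{m-1}^2+\sum_{|\beta|<m}\int_0^T\|\nabla_\eps\cZ^\beta w\|^2\le C_0+C\int_0^T(1+\|w\|_m^2),
\end{equation}
where $C_0$ does not depend on $M_0$. We claim that
\begin{equation}\label{top}
\int_0^T\|w\|_m^2\lesssim T\Big(1+\int_0^T\|w\|_m^2\Big).
\end{equation}

Let $|\beta|=m$ and $f=\cZ^\beta w$. We expand $\cZ^\beta S$ by the Leibniz formula and set aside the transport term $-(u\partial_x+v\partial_z)f$. If $\beta_2=0$, we also set aside the terms where $\cZ^\beta$ falls entirely on $\Phi[w]_x$; their sum is $\omega_z\Phi[f]_x$. By Lemma \ref{lemBS}, including its last assertion, the remaining quadratic terms have the form \eqref{prod} with $p,q\le m$ and $p+q\le m+2$. Hence $\min(p,q)+1\le m-1$. The remaining linear terms are estimated by \eqref{e2}. The sum $F$ of all these terms and of $\cZ^\beta S^e$ therefore satisfies $\|F\|\lesssim1+\|w\|_m$.

If $\beta_2=0$, then $f$ solves \eqref{lin}. The wall number \eqref{wall} equals $-\alpha\omega/\omega_z$ at $t=z=0$, so that $\alpha s/h\le\cW$. Propositions \ref{Linf} and \ref{main} (i) bound $\int_0^T\|f\|^2$ by the right-hand side of \eqref{top}.

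If $\beta_2\ge1$, we use \eqref{Zest}. The transport term contributes $O(\|f\|^2)$, since $u_x+v_z=0$ and $|v\rho'|\lesssim\rho$. With \eqref{lowest}, we get $\sup_{[0,T]}\|f\|^2\lesssim1+\int_0^T\|w\|_m^2$. This proves \eqref{top}.

\subsection{Final a priori estimate}
For small $T$, \eqref{top} gives $\int_0^T\|w\|_m^2\lesssim T$. Then \eqref{lowest} gives $\|w\|_{m-1}^2\le C_0+CT$. We choose $M_0^2=C_0+2$, and then $T$ so small that $CT\le1$. This improves \eqref{boot}, and Theorem \ref{th1} follows by continuity in time.

\section{Proof of Theorem \ref{th2}}\label{secth2}

We use primes for $z$ derivatives and set
$$V=u^s-u^s|_{z=0},\qquad V_\infty(t)=V(t,\infty),\qquad s_t=V'(t,0),\qquad s=s_0,\qquad h=-V''(0,0).$$
Thus $\cW=\alpha s/h$. Let $k$ be the integer nearest to $(s^{5/3}c_*/(\eps V_\infty(0)^2))^{3/4}$, and
$$\delta=(sk)^{-1/3},\qquad\kappa=\eps k,\qquad L=|\log\delta|,\qquad\mu_*=\frac{\gamma_*h}{s\delta}.$$
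We have $\kappa\simeq\delta\simeq\eps^{1/4}$ and
\begin{equation}\label{tune}
\kappa V_\infty(0)^2=s^2\delta c_*+O(\delta^4).
\end{equation}
In this section $o(1)$ tends to zero with $\eps$. The linearized operator is
$$\mathcal Lf=(\partial_t+u^s\partial_x-\Delta_\eps)f-u^s_{zz}\Phi[f]_x .$$
Its coefficients satisfy \eqref{coef}.

\begin{lem}\label{wave}
For $0\le t\le\delta L^2$ there is a real function $f^a$, which only contains the modes $\pm k$ and satisfies the boundary condition in \eqref{lin}, such that
$$\|f^a(t)\|\gtrsim e^{(1-o(1))\mu_*t},\qquad\|\mathcal Lf^a(t)\|_*\lesssim L^2e^{(1+o(1))\mu_*t}.$$
At $t=0$, it is smooth, $|f^a|_j+k^{-1}|f^a_{zz}|_j\le C_jk^j$ for all $j$, and $|f^a_z|\lesssim k\jb z^{-\sigma}$.
\end{lem}

We first deduce the theorem. Let $A=k^{-m-2}$ and take $\omega(0)=u^s_z(0)+Af^a(0)$. The perturbation $d=\omega-u^s_z$ solves $\mathcal Ld=-Q(d,d)$. By this equation and the lemma, $\|d(0)\|_m\lesssim k^{-2}$. The data are $K$-admissible for some $K$, and their wall numbers tend to $\cW$.

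Let $n=m+3$ and $T=n\mu_*^{-1}\log k$. Assume by contradiction that $\|d\|_{m-1}$ is bounded on $[0,T]$ along a sequence $\eps\to0$. We write $d=d^0+d^{\ne}$, where $d^0$ is the average in $x$. Since $d$ is $2\pi/k$-periodic, $\|d^\ne\|_j\lesssim k^{j+1-m}$ for $j<m$. The function $d^0$ vanishes at $t=0$, and $(\partial_t-\partial_z^2)d^0$ is the average of $-Q(d^\ne,d^\ne)$. Proposition \ref{stokes} and \eqref{Q} give $\|d^0\|_2\lesssim k^{10-2m}$. As $m\ge8$, we obtain
$$\|d\|_2\lesssim k^{3-m},\qquad\|Q(d,d)\|\lesssim k^{6-2m}\le A .$$

Let $d^1$ be the projection of $d$ on the modes $\pm k$, and fix $0<\eta<1/(12n)$. We apply Proposition \ref{main} (ii) to $d^1-Af^a$, which vanishes at $t=0$, with $\gamma'=(1+\eta/2)\gamma_*$. We find
$$\int_0^T\|d^1-Af^a\|^2\lesssim A^2L^4T^2k^{2(1+\eta)n},\qquad\text{whereas}\qquad\int_0^T\|Af^a\|^2\gtrsim A^2\delta\,k^{2(1-\eta)n}.$$
Since $T\simeq\delta L$, the ratio of these bounds is $O(L^6k^{4\eta n-1/3})$, which tends to zero. Hence
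$$\sup_{[0,T]}\|d^1\|^2\gtrsim L^{-1}A^2k^{2(1-\eta)n}\to\infty .$$
This contradiction proves Theorem \ref{th2}.

\subsection*{Proof of Lemma \ref{wave}}
We look for
$$f^a=\Re\Big(\varpi(t,z)\exp\Big(ikx-ik\int_0^t\big(u^s(t',0)+a(t')\big)dt'\Big)\Big).$$
Let $\Phi$ be the stream function of $\varpi$ for the mode $k$, given by \eqref{BS}. Up to the exponential factor, the residual is
\begin{equation}\label{res}
r=\partial_t\varpi+\kappa^2\varpi+ik\big((V-a)\varpi-V''\Phi\big)-\varpi'' .
\end{equation}

\subsubsection*{The profile}
We take $c=c_*$ in the definitions of $g$ and $\Theta$. Choose a real function $e\in C_c^\infty([0,\infty))$ such that $Y-c_*+e(Y)\ge\jb Y/2$, and set
$$E(Y)=\frac Y{Y-c_*+e(Y)},\qquad\Xi=\Theta+\cW g+E .$$
By \eqref{Thinf} and \eqref{Did}, $\partial_Y^j\Xi=O(\jb Y^{-4-j})$ and
\begin{equation}\label{Xi}
\Xi(0)=\cW,\qquad\partial_Y^2(\Xi-E)=i\big((Y-c_*)\Xi+eE\big),\qquad\Im\int_0^\infty Y\Xi\,dY=\gamma_* .
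\end{equation}
Let $\chi_0$ be a smooth cut-off equal to one on $[0,1]$. For $a\in\mathbb C$ with $|a-s\delta c_*|\le s\delta/4$, we define
$$\tilde V=V-a+s\delta\,e(z/\delta),\qquad q=V''/\tilde V,\qquad\Xi_\delta=\frac{hs_t}s\,\chi_0(z)\,\Xi(z/\delta).$$
Then $|\tilde V|\simeq\min(z+\delta,1)$ and $z|q|\lesssim\jb z^{1-\sigma}$. Let $\cK_\kappa\varpi=\Phi-z\Phi'(0)$. We define $\varpi$ by
\begin{equation}\label{varpi}
\varpi=q\phi+\Xi_\delta,\qquad\phi=s_tz+\cK_\kappa\varpi .
\end{equation}
This equation is solvable in $\mathcal X=L^1(\jb z\,dz)$, with uniform bounds. Indeed, $\cK_0\varpi=\int_0^z(z-z')\varpi\,dz'$, so that $1-q\cK_0$ is a Volterra operator, whose inverse is bounded by Gronwall's lemma. Moreover $|(\cK_\kappa-\cK_0)\varpi|\lesssim\kappa z\|\varpi\|_{\mathcal X}$ by \eqref{BS2}. The solution is holomorphic in $a$, smooth in $t$, and
$$|\phi'|+|\Phi'|+\kappa|\Phi|\lesssim1,\qquad|\varpi|\lesssim\jb z^{1-\sigma}.$$
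Since $V=s_tz+\cK_0V''$, we have
$$(1-q\cK_\kappa)(\varpi-V'')=V''(V/\tilde V-1)+q(\cK_\kappa-\cK_0)V''+\Xi_\delta,$$
and consequently
\begin{equation}\label{close}
\|\varpi-V''\|_{\mathcal X}\lesssim\delta L,\qquad|\phi-V|\lesssim\delta Lz .
\end{equation}

\subsubsection*{The dispersion relation}
We have $\phi=\Phi+z\mathcal F$, where $\mathcal F(t,a)=s_t-\Phi'(0)$. We choose $a$ so that $\mathcal F=0$. By \eqref{varpi},
\begin{equation}\label{ray}
(V-a)\varpi-V''\phi=-s\delta\,e(z/\delta)\,q\phi+(V-a)\Xi_\delta .
\end{equation}
The integral of the right-hand side is $O(\delta^2)$. Since $\varpi=\phi''-\kappa^2\Phi$, the integral of the left-hand side is
$$(V_\infty-a)\mathcal F+as_t-\kappa^2\int_0^\infty(V-a)\Phi .$$
We have $\int|V-V_\infty||\Phi|\lesssim1$. By \eqref{close} and $\int zV''=-V_\infty$,
$$\kappa^2\int_0^\infty\Phi=\int_0^\infty(e^{-\kappa z}-1)\varpi=\kappa V_\infty+O(\delta^2L).$$
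Therefore
$$(V_\infty-a)\mathcal F=\kappa V_\infty^2-as_t+O(\delta^2L).$$
By \eqref{tune} and Rouch\'e's theorem, $\mathcal F(t,\cdot)$ has a unique zero in the disc, and it satisfies
$$a(t)=s\delta c_*+O(\delta^2L^2).$$
From now on $a=a(t)$. Then $\phi=\Phi$, and $\varpi(0)=hs_t\cW/s=\alpha\Phi'(0)$, which is the boundary condition.

Cauchy's estimate gives $|\partial_a\mathcal F|\gtrsim1$ at this zero. We also have $z(|\partial_tq|+|\tilde V\partial_aq|)\lesssim\jb z^{1-\sigma}$. Differentiating \eqref{varpi}, we first obtain $|\partial_t\mathcal F|\lesssim1$, hence $|\dot a|\lesssim1$. The total time derivative of $\varpi$ then satisfies
\begin{equation}\label{dt}
|\partial_t\varpi|\lesssim\big(L+(z+\delta)^{-1}\big)\jb z^{1-\sigma}.
\end{equation}

\subsubsection*{The growth rate}
Since $\int\varpi\overline\Phi$ is real, \eqref{varpi} gives
$$\Im a\int_0^\infty(-V'')\,|\phi/\tilde V|^2\,dz=\Im\int_0^\infty\Xi_\delta\,\overline\phi\,dz .$$
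By \eqref{close} and dominated convergence, the integral on the left is $s+o(1)$. By \eqref{Xi}, the right-hand side is $hs\delta^2(\gamma_*+o(1))$. Thus $k\Im a=(1+o(1))\mu_*$, uniformly in $t$. As $\Phi'(0)=s_t$, this proves the lower bound for $\|f^a\|$.

\subsubsection*{The residual}
It suffices to show that $\min(z,1)|r|\lesssim L^2\jb z^{1-\sigma}$. The first two terms in \eqref{res} satisfy this bound, by \eqref{dt}. For $z\ge1$ so do the others, by \eqref{ray} and $k\Xi_\delta=O(\delta)$.

For $z\le1$, let $\mathcal O_n$ denote the functions whose derivatives of order $j\le2$ are $O((z+\delta)^{n-j})$. With $Y=z/\delta$, we have $\phi\in\mathcal O_1$, $1/\tilde V\in\mathcal O_{-1}$ and, since $t\le\delta L^2$ and $\phi''$ is bounded,
$$V''+h\in L^2\mathcal O_1,\qquad\phi-sz\in L^2\mathcal O_2,\qquad V-a-s\delta(Y-c_*)\in L^2\mathcal O_2 .$$
It follows that $q\phi+hE(Y)$ and $\Xi_\delta-h\Xi(Y)$ belong to $L^2\mathcal O_1$. Using \eqref{ray}, the decay of $e$ and $\Xi$, and $ks\delta=\delta^{-2}$, we obtain
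$$ik\big((V-a)\varpi-V''\phi\big)-\varpi''=\frac h{\delta^2}\Big(i\big(eE+(Y-c_*)\Xi\big)-\partial_Y^2(\Xi-E)\Big)+O\Big(\frac{L^2}{z+\delta}\Big).$$
The main term vanishes by \eqref{Xi}, which gives the required bound.

Finally, the estimates at $t=0$ follow by differentiating $\varpi=q\phi+\Xi_\delta$ and $\phi''=\varpi+\kappa^2\phi$. For $z\le1$, each derivative $\partial_z$ costs at most a factor $C\delta^{-1}$, and $\delta^{-2}\lesssim k$. For $z\ge1$, we use $|\partial_z^jq|\lesssim z^{-\sigma-j}$, the boundedness of $\phi/z$, $\phi'$ and $\kappa\phi$, and $\varphi\kappa\le k$. This completes the proof of Lemma \ref{wave}.

\section{Proof of Theorem \ref{th3}}\label{secth3}

By the proof of Proposition \ref{Linf}, $\omega^\eps$ and $\omega^\eps_z$ are bounded and equicontinuous on compact sets. Along a subsequence, they converge locally uniformly to some $\omega^P$ and $\omega^P_z$, and $w^\eps$ has the same limit as $\omega^\eps$. By \eqref{unif},
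$$\int_R^\infty|w^\eps|\,dz\lesssim\Big(\int_R^\infty\rho\,dz\Big)^{1/2}\lesssim R^{(1-\sigma)/2}+\sqrt\eps .$$
Hence $\int_z^\infty w^\eps$ converges uniformly to $\int_z^\infty\omega^P$. We set $u^P=U-\int_z^\infty\omega^P$. Then \eqref{hydro} gives \eqref{exp} along the subsequence.

Since $u^\eps_{xx}$ is bounded, $u^\eps_x$ and $v^\eps$ also converge locally uniformly, and we can pass to the limit in \eqref{vort}. We obtain the Robin condition and the $z$ derivative of the equation in \eqref{P}. The limit satisfies \eqref{unif}, \eqref{coef} and \eqref{point} with $\eps=0$. This gives enough decay to integrate from $z=\infty$, so that $u^P$ solves \eqref{P}.

It remains to see that the limit does not depend on the subsequence. Let $\omega_1$, $\omega_2$ be two limits. Their difference $d=\omega_2-\omega_1$ vanishes at $t=0$. It solves \eqref{lin} with $\eps=0$, with the coefficients of the first solution and with
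$$F=-\Phi[d]_z\,\partial_x\omega_1-Q(d,d).$$
Integration by parts in $\partial_x$ and $Z$ produces no boundary term, and gives $|d|_j^2\lesssim|d|_{j-1}|d|_{j+1}$. Hence $|d|_1|d|_2\lesssim\|d\|\,|d|_3\lesssim\|d\|$, and $\|F\|\lesssim\|d\|$ by \eqref{Q} and Lemma \ref{lemBS}. Proposition \ref{main} (i) yields
$$\int_0^T\|d\|^2\le CT\int_0^T\|d\|^2 .$$
If $CT<1$, then $d=0$. The whole family therefore converges, and Theorem \ref{th3} is proved.

\end{document}
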